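# Smoothing three-dimensional RCD and Alexandrov spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact noncollapsed $\mathrm{RCD}(K,3)$ space is a Gromov–Hausdorff limit of closed Riemannian 3-manifolds with $\mathrm{Ric}\ge K$ if and only if it is a closed topological manifold. The same holds for three-dimensional Alexandrov spaces and the bound $\sec\ge K$. In both cases we construct a Ricci flow coming out of the space.

## 1. Introduction

Kitabeppu and Lakzian [KL] asked whether every RCD space is a Ricci limit, and classified the spaces of dimension less than two. Noncollapsed $\mathrm{RCD}(K,2)$ spaces are Alexandrov surfaces [LS], and closed Alexandrov surfaces can be smoothed (see [Ri]). In dimension three there is an obstruction: noncollapsed Ricci limits are topological manifolds [S1], while the suspension of $\mathbb{RP}^2$ is not. We prove that this is the only obstruction.

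We treat two cases together. A *$K$-space* is a space without boundary of one of the following kinds.

* **(Ric)** $(X,d,\mathcal H^3)$ is $\mathrm{RCD}(K,3)$. Here $m(g)$ denotes the least eigenvalue of $\mathrm{Ric}_g$.
* **(Sec)** $(X,d)$ is a three-dimensional Alexandrov space of curvature $\ge K$. Here $m(g)$ denotes the least sectional curvature of $g$.

In both cases $R$ denotes scalar curvature.

**Theorem 1.** *Let $X$ be a compact $K$-space that is a topological manifold, and let $G$ be a finite group of isometries. Then $X$ has a smooth structure and smooth $G$-invariant metrics $g_i$ such that*
$$m(g_i)\ge K,\qquad d_{g_i}\to d\ \text{ uniformly}.$$
*There is also a $G$-invariant Ricci flow $g(t)$ on $X$, $0<t\le T$, with*
$$|\mathrm{Rm}|\le C/t,\qquad m\ge -C,\qquad d-C\sqrt t\le d_{g(t)}\le e^{Ct}d.$$
*If $K\ge0$, then $m(g(t))\ge K$.*

**Corollary 2.** *The compact noncollapsed limits of closed 3-manifolds with $m\ge K$ are exactly the compact $K$-spaces that are topological manifolds.*

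**Corollary 3.** *(a) Every compact noncollapsed $\mathrm{RCD}(K,3)$ space without boundary is a measured Gromov–Hausdorff limit, with normalized measures, of closed 5-manifolds with $\mathrm{Ric}\ge K$.*

*(b) Every compact three-dimensional Alexandrov space of curvature $\ge K$, with or without boundary, is a limit of closed 5-manifolds with $\sec\ge\min(K,0)$.*

By [BPS, Theorem 1.1], Theorem 1 also shows that cross-sections of tangent cones of noncollapsed four-dimensional Ricci limits are themselves Ricci limits.

**Previous results.** Case (Sec) is posed as an open problem in [LMPS, §2], where it is dated to the late 1980s. That paper solves it for nonnegatively curved polyhedral manifolds, and records another special case due to Spindeler. Ricci flows were known from spaces already assumed to be smooth limits [S1], and from certain spaces with isolated conical or edge singularities [GS, La]. Flowing general RCD and Alexandrov spaces is among the open problems of [S2]. The topology of noncollapsed $\mathrm{RCD}(K,3)$ spaces without boundary was determined in [BPS, DP], but those results give no curvature-preserving smoothing.

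**Method.** As in [LMPS], we first construct smooth approximations with
$$m+\delta R\ge K-8\delta,$$
then run the Ricci flow and let $\delta\to0$. The new point is how to obtain this inequality without information on the singular set.

We smooth $X$ with an error that is small *relative to its local deviation from flatness*. In dimension three, a local peak of this deviation forces a comparable amount of positive scalar curvature. A conformal change spreads that positivity and absorbs the errors.

We adapt ideas from the slicing theorem [CN, BPS], Kiselman's minimum principle [Ki], Ehrlich's conformal deformations [Eh], and gluing by embeddings as in [KlL].

## 2. Known facts

A ball of radius $r$ is *$v$-noncollapsed* if its volume is at least $v\cdot\frac43\pi r^3$. Rescale $X$ so that $|K|\le1$. Fix $v\in(0,1/2)$ such that all balls of radius at most 1 are $2v$-noncollapsed. In case (Sec), a $K$-space is $\mathrm{RCD}(2K,3)$ [Pe].

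**(F1)** Pointed noncollapsed limits of $K$-spaces are $K$-spaces, and $\mathcal H^3$ converges. Collapsed limits have Hausdorff dimension at most 2 [DG, BNS]. Tangent cones have the form $C(Z)$, with $Z$ a closed Alexandrov surface of curvature $\ge1$ [DG, LS]. If $X$ is a manifold, then $Z$ is a sphere [BPS, Theorem 1.8]. A 0-space containing a line, or carrying an entire harmonic function with $|\nabla u|=1$, is the product of $\mathbb R$ and a nonnegatively curved surface [Gi, LS].

**(F2)** We use the standard Harnack, gradient, mean value, heat kernel and segment inequalities, and good cutoff functions. We also use Bochner's inequality with Hessian term, and $\operatorname{tr}\mathrm{Hess}=\Delta$ [Han]. Along converging spaces, bounded harmonic functions subconverge locally uniformly and strongly in $W^{1,2}_{loc}$. Conversely, a solution of $\Delta u=\psi$ on a limit ball, with $\psi$ Lipschitz, is such a limit of solutions on any smaller ball [AH].

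**(F3)** On a ball in a 0-space, a harmonic map to $\mathbb R^3$ with orthonormal gradients is a local isometry. Suppose that $\kappa_k$-spaces, $\kappa_k\to0$, converge to $\mathbb R^3$, and that harmonic maps on balls converge to an isometry. Then on smaller balls these maps are eventually homeomorphisms onto open sets [BNS, CJN, HP].

**(F4)** Let $\mathcal Y$ be the set of superharmonic functions on $\mathbb C$ satisfying
$$w\ge-(1-v)\log(1+|z|)-\text{const}.$$
Up to constants, these are the logarithmic potentials of measures $\omega=-\Delta w$ of mass at most $2\pi(1-v)$. The complete nonnegatively curved surfaces without boundary and with asymptotic area ratio $\ge v$ are exactly
$$Y_w=(\mathbb C,e^{2w}|dz|^2),\qquad w\in\mathcal Y.$$
Isometries between them are similarities of $\mathbb C$. Convergence in $L^1_{loc}$ within $\mathcal Y$ implies locally uniform convergence of distances [Re, Hu].

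**(F5)** Consider a complete three-dimensional Ricci flow on $[\frac12,1]$ with bounded curvature, $\mathrm{Ric}\ge0$, and all balls $v$-noncollapsed. Then $|\mathrm{Rm}|\le A_0(v)$ at time 1 [S1, ST].

## 3. Almost flat balls

Fix a smooth radial probability density $\Phi$ on $\mathbb R^3$ that is positive exactly on the open unit ball. For a harmonic map $u:U\to\mathbb R^3$, put $a(u)=(\langle\nabla u^i,\nabla u^j\rangle)$. The *defect* of $u$ is $\int_U|I-a(u)|\,d\mathcal H^3$.

In this section, pointed $\kappa_k$-spaces $H_k$ converge to $\mathbb R^3$, with $b_k\to0$ and $\kappa_k/b_k\to\kappa\in\mathbb R$. The sets $U_k\subset H_k$ are balls, or intersections of two balls, converging to $U$. A *chart* is a sequence of harmonic maps $u_k:U_k\to\mathbb R^3$ with defect $O(b_k)$. All assertions are local in $U$ and hold along a subsequence. We usually omit $k$.

By (F2), a chart is uniformly Lipschitz and, after a rigid motion, converges to the identity. By (F3) and the area formula [AK],
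$$u_*(\sqrt{\det a}\;\mathcal H^3)=dz.\tag{1}$$
Define
$$g[u](z)=I+\int\Phi(z-u(x))\,(I-a(x))\,d\mathcal H^3(x).$$
The integral is over a relatively compact subdomain, and $z$ is at distance greater than 1 from the boundary of its image. Write $\mathrm{Rm}'$ for the linearization of curvature at the Euclidean metric.

**Lemma 4.** *Let $u$ be a chart.*

*(a) The tensors $h_k=(I-a)/b$ converge strongly in $L^1_{loc}$ to a tensor $h$ with $\operatorname{div}h=\frac12d\operatorname{tr}h$.*

*(b) With $e=(z'-z)/|z'-z|$,*
$$\frac{d(u^{-1}z,u^{-1}z')-|z-z'|}{b}\longrightarrow\frac12\int_{[z,z']}h(e,e)\quad\text{in }L^1_{loc}(dz\,dz').$$

*(c) We have $g[u]=I+b\,\Phi*h+o(b)$ smoothly, and $m(g[u])\ge\kappa_k-o(b)$.*

*(d) If $u'$ is another chart on $U$, then after a rigid motion $u'=u+b\,\xi\circ u+o(b)$ uniformly, where $\xi$ is a harmonic vector field. Moreover $h'=h-2\operatorname{sym}\nabla\xi$, and*
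$$(\mathrm{id}+b\xi)^*g[u']=g[u]+o(b)\quad\text{smoothly}.$$

*Proof.* (a) Fix a vector $p$. The functions $f=-h_k(p,p)$ are bounded in $L^1$, and Bochner's inequality gives $\Delta f\ge-C$. Thus $\Delta f$ has locally bounded total variation. Let $\mu$ be its restriction to a small ball, and let $P_t$ be the heat semigroup.

The function $f+\int_0^1P_t\mu\,dt$ is bounded in $L^1$ and has bounded Laplacian on the ball, so it is uniformly Lipschitz inside. For fixed $s>0$, the function $\int_s^1P_t\mu\,dt$ is uniformly Lipschitz, while $\|\int_0^sP_t\mu\,dt\|_1\le Cs$. So $h_k$ is uniformly Lipschitz up to an arbitrarily small $L^1$ error. This gives strong compactness.

In particular, $h_k$ is uniformly integrable. Since $a$ is bounded, every continuous function $F$ that is differentiable at $I$ satisfies
$$F(a)=F(I)-b\,DF(h_k)+o(b)\quad\text{in }L^1.\tag{2}$$
For a test function $\psi$, harmonicity and (1) give
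$$\int a^{ij}\,\partial_j\psi(u)\,d\mathcal H^3=0=\int\sqrt{\det a}\;\partial_i\psi(u)\,d\mathcal H^3.$$
Subtracting and applying (2) gives the identity for $\operatorname{div}h$.

(b) For almost every pair $z=u(x)$, $z'=u(x')$, differentiate $e\cdot u$ along the geodesic $\gamma$ from $x$ to $x'$. This gives
$$|z-z'|\le\int_\gamma\sqrt{a(e,e)}\le d(x,x')-\frac b2\int_\gamma h_k(e,e).$$
The last integral converges in $L^1$ to $\int_{[z,z']}h(e,e)$, by the segment inequality and the Lipschitz approximations in (a).

Conversely, $d(x,x')\le\mathcal H^1(u^{-1}[z,z'])$, since the preimage is an arc. For fixed $e$, the projection of $u$ to $e^\perp$ has coarea factor $\sqrt{\operatorname{cof}a(e,e)}$. By (1) and (2),
$$u_*\big(\sqrt{\operatorname{cof}a(e,e)}\;\mathcal H^3\big)=\big(1+\tfrac b2h(e,e)\big)dz+o(b)$$
in total variation, uniformly in $e$. Apply the coarea formula and integrate over all segments. We obtain
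$$\mathcal H^1(u^{-1}[z,z'])=|z-z'|+\frac b2\int_{[z,z']}h(e,e)+o(b)$$
in $L^1$. The two bounds prove (b).

(c) The expansion follows from (a). It remains to prove $m(\mathrm{Rm}'(\Phi*h))\ge\kappa$.

In case (Ric), (a) gives $\mathrm{Ric}'(h)=-\frac12\Delta h$. Test Bochner's inequality against $\psi\circ u$, whose Laplacian is $a^{ij}\partial_{ij}\psi(u)$. In the limit, $-\frac12\Delta h\ge\kappa I$ as distributions. Now convolve with $\Phi$.

In case (Sec), we use the Lang–Schroeder–Sturm inequality for comparison angles [St]. For weights $c_i\ge0$, it states that
$$\sum_{i,j=1}^4c_ic_j\,d(x_0,x_i)\,d(x_0,x_j)\cos\tilde\angle_{\kappa_k}(x_ix_0x_j)\ge0.$$
Take $z_0$ inside the tetrahedron $z_1z_2z_3z_4$, which is an open condition. Put $v_i=z_i-z_0$, and choose the weights with $\sum c_iv_i=0$ and $\sum c_i=1$. Let $E_{ij}$ be the mean of $h(z_i-z_j,z_i-z_j)$ over $[z_i,z_j]$. By (b) and the law of cosines, almost every configuration satisfies
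$$\sum c_ic_j(E_{0i}+E_{0j}-E_{ij})\ge\frac\kappa3\sum c_ic_j|v_i\wedge v_j|^2.\tag{3}$$
Averaging over translations gives (3) for $\Phi*h$. By continuity it then holds for all configurations, including degenerate ones.

Adding a tensor $\operatorname{sym}\nabla\xi$ does not change the left side, because $\sum c_iv_i=0$. We may therefore use linearized normal coordinates at $z_0$. Take the four vectors $v_i$ to be $\pm se_1,\pm se_2$. Then $E_{0i}=O(s^5)$ and
$$E_{ij}=-\tfrac13\sec'(e_1,e_2)\,|v_i\wedge v_j|^2+O(s^5).$$
Letting $s\to0$ gives $\sec'\ge\kappa$.

(d) Outside a set of measure $O(b)$, both Gram determinants exceed $1/2$. Hence (b) gives
$$\iint\big|\,|u(x)-u(y)|-|u'(x)-u'(y)|\,\big|\,d\mathcal H^3\,d\mathcal H^3=O(b).$$
By Fubini's theorem, choose four points $y_i$ in uniformly general position such that the integrand is $O(b)$ at each pair $(y_i,y_j)$, and its integral in $x$ is $O(b)$ at each $y=y_i$. Align the two image tetrahedra up to $O(b)$. Distances to the vertices determine a point in a Lipschitz way, so $\|u'-u\|_1=O(b)$.

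By (F2), the harmonic maps $(u'-u)/b$ converge uniformly and in $W^{1,2}$ to a harmonic field $\xi$. Expanding $a(u')$ gives the formula for $h'$. The last assertion follows from $\Phi*\nabla\xi=\nabla\xi$. ∎

## 4. Spaces that split a line

Let $\mathcal S$ be the compact class of pointed spaces $P=\mathbb R\times Y_w$, $w\in\mathcal Y$. The *curvature measure* of $P$ is $dt\otimes\omega$.

Let $\bar\Phi$ be the two-dimensional marginal of $\Phi$, and put
$$w_s(z)=\int w(z+e^sy)\,\bar\Phi(y)\,dy.$$
This function is smooth in $(z,s)$. The mass bound on $\omega$ gives $-(1-v)\le\partial_sw_s\le0$. So the equation $w_s(z)+s=0$ has a unique smooth solution $s(z)$. Define
$$\tilde w=-s(z),\qquad\tilde P=\mathbb R\times Y_{\tilde w}.$$
We regard $P$ and $\tilde P$ as two metrics on the same set.

**Lemma 5.**

*(a) We have $\tilde w\in\mathcal Y$ and $\tilde w\le w$. Every isometry $P\to P'$ is an isometry $\tilde P\to\tilde P'$.*

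*(b) If $P_k\to P$, then $\tilde P_k\to\tilde P$ smoothly, compatibly with the identity maps, and the curvature measures converge weakly.*

*(c) There is $\sigma(v)\in(0,\frac12)$ such that $\tilde P$ has injectivity radius greater than $2\sigma$, and $R>0$ on the $2\sigma$-ball in $\tilde P$ about any point of $\mathbb R\times\operatorname{supp}\omega$.*

*(d) Uniformly over $\mathcal S$, we have $d_{\tilde P}/d_P\to1$ as $d_P\to\infty$.*

*(e) Suppose $\omega_k$ has mass $O(b_k)$ on bounded sets, with $b_k\to0$. Then $P_k$ has a chart on the ball of radius 100 in which the metric of $\tilde P_k$ is $I+b_k\Phi*h+o(b_k)$, smoothly. The linearized scalar curvature of $h$ is $2\lim dt\otimes\omega_k/b_k$.*

*Proof.* (a) Superharmonicity gives $\tilde w\le w$. Fix $z$, and regard $p=\nabla s(z)$ as a complex number. By rotational symmetry,
$$w_{s+\operatorname{Re}\bar p(z'-z)}(z')=\int w\big(z'+e^{s+\bar p(z'-z)}y\big)\bar\Phi(y)\,dy.$$
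The argument of $w$ is holomorphic in $z'$. Taking the Laplacian of the defining equation therefore gives
$$(1+\partial_sw_s)\,\Delta s=\int|1+\bar p(y-z)|^2\,e^{-2s}\,\bar\Phi(e^{-s}(y-z))\,d\omega(y)\ge0.\tag{4}$$
Thus $\tilde w$ is superharmonic. The inequality $e^s=e^{-w_s}\le C(1+|z|+e^s)^{1-v}$ gives the lower bound required in $\mathcal Y$.

The construction commutes with similarities of $\mathbb C$. The splitting of $P$ is unique unless $P=\mathbb R^3$, in which case $\tilde P=P$. This proves (a).

(b) Put the base point at 0 and normalize by $s(0)=0$. Then
$$w(z)=-\frac1{2\pi}\int\big(\log|z-y|-(\bar\Phi*\log|\cdot|)(y)\big)\,d\omega(y).$$
The kernel tends to zero as $y\to\infty$, so these functions form a compact set in $L^1_{loc}$. Apply (F4), (a) and the implicit function theorem.

(c) In this normalization, $s$ and $\nabla s$ are uniformly bounded near 0. If $0\in\operatorname{supp}\omega$, the integral (4) is positive for $z$ in a uniform neighbourhood of 0. The injectivity radius bound follows from (b).

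(d) Rescale a sequence of pairs to have distance 1, so that the smoothing scale tends to zero. We may assume $w_k\to w$. For each fixed $s_0$, we eventually have $(w_k)_{s_0}\le\tilde w_k\le w_k$ on compact sets. Hence $\tilde w_k\to w$ in $L^1_{loc}$, and (F4) applies.

(e) The normalized $w_k$ tend to zero. On $|z|<200$, write $w_k=l_k+p_k$. Here $p_k$ is the potential of the restriction of $\omega_k$ to that disc, and $l_k\to0$ is harmonic. Choose holomorphic coordinates $\hat z_k\to z$ with $|d\hat z_k|=e^{l_k}|dz|$.

By Jensen's inequality, $\exp(c|p_k|/b_k)$ is bounded in $L^1$ for some $c>0$. Also $p_k/b_k$ converges in $L^1$ to some $p$. Thus $(t,\hat z_k)$ is a chart with $h=2p|dz|^2$.

Radial averaging fixes $l_k$, and $s(z)\to0$ smoothly. Hence $\tilde w_k=l_k+b_k\bar\Phi*p+o(b_k)$, which proves (e). ∎

## 5. Removing the vertices

A pair $(x,t)$ in a metric space is *$\eta$-split* if the space, rescaled by $1/t$ and pointed at $x$, is within pointed Gromov–Hausdorff distance $\eta$ of $\mathcal S$.

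**Lemma 6.** *Given $\eta>0$, the following holds for all sufficiently small $\lambda$. Suppose $(X,d/r_k,y)$ converges to a tangent cone. Then for $r=r_k$ with $k$ large, there is an open set $\Omega$ with $B(y,r)\subset\Omega\subset B(y,3r)$ such that $(x,t)$ is $\eta$-split whenever*
$$x\in\Omega\setminus B(y,10^{-4}r),\qquad\lambda\operatorname{dist}(x,X\setminus\Omega)\le t\le10\lambda r.$$

*Proof.* Rescale so that $r=1$, and put $|x|=d(x,y)$ and $\alpha=10^{-4}$. By (F2), there are harmonic functions $u$ on $\{\alpha/4<|x|<5\}$ converging to the function $1/|x|$ on the cone. To see this, first modify $1/|x|$ near the tip and approximate the resulting Poisson equation.

Put $f=|\nabla u|^{1/2}$. Since $\operatorname{Hess}u$ is trace free, $|\nabla|\nabla u||^2\le\frac23|\operatorname{Hess}u|^2$. Apply Bochner's inequality to $(|\nabla u|^2+\epsilon)^{1/4}$ and let $\epsilon\to0$. This gives $\Delta f\ge-o(1)f$.

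The limit of $f$ is again the harmonic function $1/|x|$. Testing against good cutoffs shows that the mass of $\nu=|\Delta f|$ on $\{\alpha/2\le|x|\le4\}$ tends to zero.

For $\alpha\le|x|\le3$ and $t\le\alpha/2$, let $F(x,t)$ be the mean of $f$ on $B(x,t/10)$. For a small constant $\gamma$, call $t$ *good* at $x$ if
$$\nu(B(x,t))<\gamma\,t\,F(x,t).$$
Suppose $t$ is good, and let $\bar f\ge0$ be the harmonic replacement of $f$ on $B(x,t)$. Duality with the Dirichlet problem gives $\|f-\bar f\|_1\le Ct^2\nu(B(x,t))$. For small $\gamma$, the Harnack, gradient and mean value inequalities show that $\bar f(x)$ is comparable to $F(x,t)$, and that for $\theta\le1/4$,
$$\sup_{B(x,t/4)}f\le CF(x,t),\qquad\frac1{(\theta t)^3}\int_{B(x,\theta t)}\Big|\frac f{\bar f(x)}-1\Big|\le C(\theta+\gamma\theta^{-3}).\tag{5}$$
Thus $u/\bar f(x)^2$ has bounded gradient on $B(x,\theta t)$, of length close to 1 in the mean.

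Choose $\theta$ small, and then $\gamma$ small. By compactness and (F1), there is $c_\eta\in(0,1)$ such that $(x,c_\eta t)$ is $\eta$-split for every good $t$. We require $10\lambda\le c_\eta\alpha/2$.

Let $t(x)$ be the supremum of the radii that are not good, or zero if there are none. Then $t(x)\to0$ uniformly as $k\to\infty$. Suppose $t(x)>0$. Iterating the first inequality of (5) over radii larger than $t(x)$, and using that $f$ is bounded, gives
$$\operatorname*{osc}_{B(x,10t(x)/\lambda)}u\le C_\lambda\,t(x)F(x,t(x))^2\le C_{\lambda,\gamma}\,\nu(B(x,t(x))).$$
By Vitali's covering lemma, the image under $u$ of $\bigcup_xB(x,2t(x)/\lambda)$ has length tending to zero. Choose $s\in(0.4,0.9)$ outside this image, and set
$$\Omega=B(y,1)\cup\{1\le|x|<3,\ u>s\}.$$
For $x\in\Omega$ with $|x|\ge\alpha$, we have $\lambda\operatorname{dist}(x,X\setminus\Omega)\ge2t(x)$. So for every $t$ in the statement, $t/c_\eta$ is good. ∎

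### Caps

For $y\in X$, choose a tangent cone $C(Z)$ together with a limit action of the stabilizer $G_y$. We claim that $C(Z)$ is an equivariant pointed limit of closed smooth manifolds with $\sec>0$.

Write $Z=(S^2,e^{2w}g_{S^2})$, with $G_y$ acting through $O(3)$. The curvature bound reads $1-\Delta w\ge e^{2w}$. By Jensen's inequality, it is preserved when $w$ is smoothed by the round heat flow, and the distances converge [Re, Ri]. After slight rescaling, we obtain smooth invariant metrics of curvature $>1$.

Each such metric embeds as a convex surface in $S^3$, uniquely up to congruence [Po]. Its cone therefore bounds an invariant convex cone in $\mathbb R^4$. Truncate this cone far out, and approximate it by invariant smooth convex bodies with positive principal curvatures. Their boundaries prove the claim.

### A modified space

Fix $\eta$, then a small $\lambda$, then a much smaller $\zeta$. For each $y$, choose $r=r_y\le\zeta$, constant along orbits, with the following properties.

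* Lemma 6 holds, and $(X,d/r,y)$ is $\zeta$-close to its tangent cone.
* The $10r$-balls about distinct points of $Gy$ are disjoint.
* There is a closed smooth $G_y$-manifold $(\Gamma_y,o)$ with $\sec\ge1$ whose $r$-ball is equivariantly $\zeta r$-close to $B(y,r)$. We call it the *cap*.

For the last condition, choose the smooth approximation of the cone first and $r$ afterwards.

Cover $X$ by a finite $G$-invariant family of domains $\Omega$ from Lemma 6, and put
$$\rho_0(x)=\lambda\max_\Omega\operatorname{dist}(x,X\setminus\Omega).$$
If $(x,\rho_0(x))$ is not $\eta$-split, then $x\in B(y,10^{-4}r_y)$ for the centre $y$ of a maximizing domain. Call such centres *essential*.

For essential $y$, the $\lambda$-Lipschitz property gives $\lambda r_y/2\le\rho_0\le4\lambda r_y$ on $B(y,r_y/2)$. By Lemma 6, all non-split points of that ball lie in $B(y,10^{-4}r_y)$.

Choose a maximal $G$-invariant set $\mathcal V$ of essential centres for which the balls $B(y,r_y/100)$ are disjoint. If the balls of an essential $y'$ and of $y\in\mathcal V$ meet, then $r_{y'}\le8r_y$. Hence $B(y',10^{-4}r_{y'})\subset B(y,r_y/2)$. It follows that all non-split points lie in $\bigcup_{y\in\mathcal V}B(y,10^{-4}r_y)$.

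Place $X$ and the $r_y$-balls of these caps in one $G$-space realizing the approximations. With $\ell_y=r_y/1000$, define
$$W=\Big(X\setminus\bigcup_{y\in\mathcal V}B(y,\ell_y)\Big)\cup\bigcup_{y\in\mathcal V}\bar B_{\Gamma_y}(o,\ell_y).$$
Give $W$ the restricted distance and the volume measures of its pieces. The *host* of a point is $X$ or the cap containing it. The *seam* of $y$ is the region $0.9\,\ell_y\le d(\cdot,y)\le1.1\,\ell_y$.

Extend $\rho_0$ to an invariant $\lambda$-Lipschitz function, and put
$$\rho=\min\Big\{\rho_0,\ \min_{y\in\mathcal V}\big(t_y+10^5\lambda\operatorname{dist}(\cdot,B_{\Gamma_y}(o,\ell_y/2))\big)\Big\}.$$
Here $t_y>0$ is constant along orbits, and so small that $\Gamma_y$ is $\eta$-close to $\mathbb R^3$ at scales up to $t_y$. Outside the $0.6\,\ell_y$-balls, $\rho=\rho_0$. Also $\rho\le\zeta$ and $\operatorname{Lip}\rho\le10^5\lambda$.

As the parameters tend to zero in the stated order, $W$ converges equivariantly to $X$ and has three further properties.

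**(W1)** *Every $(x,\rho(x))$ in $W$ is $2\eta$-split.*

It suffices to show that the pair is $\eta$-split in its host. Only cap points with $\ell_y/2\le d(x,o)\le\ell_y$ remain to be checked. Such a point has two points at distance about $\ell_y/4$ with comparison angle close to $\pi$. Angle monotonicity preserves this at all smaller distances. Since $\rho/\ell_y=O(\lambda)$, the splitting theorem applies.

**(W2)** *At every point $x$ and scale $t\in[\rho(x),1]$, the space $W$ is $o(1)$-close to $X$ or to a cap, in the rescaled pointed measured sense.*

Caps with $r_y\le t/\sqrt\zeta$ displace points by at most $\sqrt\zeta\,t$, and they approximate the removed balls in measure by (F1). Suppose a larger cap meets $B(x,At)$, with $A$ fixed. Then $\rho(x)<\sqrt\zeta\,r_y\ll\lambda r_y$. So $x$ lies in the $0.6\,\ell_y$-ball, and $B(x,At)$ lies in the cap.

**(W3)** *For fixed $A$, points with $d(x,x')\ge10A\rho(x)$ are joined by a chain of length $(1+o(1))d(x,x')$ whose steps have lengths between $A\rho$ and $10A\rho$.*

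If both points are within $2\ell_y$ of some $y\in\mathcal V$, follow a geodesic of its cap. Otherwise follow a geodesic of $X$, and replace each passage through a removed ball by a geodesic of the cap. Each replacement costs $O(\zeta r_y)$, while the original geodesic has length at least $\ell_y/2$ in $B(y,2\ell_y)$. The resulting curve has jumps $o(\rho)$ and stays within $o(\rho)$ of $W$. Sampling it gives the chain.

## 6. A smoothing with small relative error

Fix $\delta\in(0,\frac1{10})$, and a constant $L=L(\delta,v,|G|)$ to be specified in §7. Consider a sequence of parameters
$$\varepsilon\gg\eta\gg\lambda\gg\zeta\longrightarrow0,$$
each sufficiently small in terms of its predecessors. All $o(\cdot)$ estimates are uniform in the points or indices involved. To prove one, it suffices to take arbitrary indices and check it along a subsequence.

By Lemma 5, choose $r_*(v)<\sigma/1000$ such that $d_{\tilde P}\le200r_*$ implies $d_P\le1/20$. Take a maximal $r_*\rho/10$-separated subset of $W$ and all its $G$-translates, counted with multiplicity. This gives points $x_j$, $j\in J$, with $G$ acting freely on $J$. We make all choices equivariantly.

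Near $x_j$, we measure lengths in units of $\rho_j=\rho(x_j)$. Write $i\sim j$ if $d(x_i,x_j)\le\min(\rho_i,\rho_j)$, and let $n(i,j)$ be the graph distance.

### Deviation from flatness

Let $H_j$ be the host of $x_j$. Let $e_j$ be the infimum of the defects of harmonic maps on $B_{H_j}(x_j,10)$, truncated at 1. Choose $P_j=\mathbb R\times Y_j$ as in (W1), and let $\mu_j$ be the curvature of the ball of radius 20 in $Y_j$. Define
$$\beta_j=\max\{e_j,\ \rho_j^2,\ \mu_j\mathbf 1_{\mu_j\ge\varepsilon}\},\qquad b_j=\max_iL^{-n(i,j)}\beta_i.$$
Adjacent values of $b$ differ by a factor of at most $L$. Call $j$ a *peak* if $b_j=\beta_j$. Every other $j$ has a neighbour $i$ with $b_i=Lb_j$.

We record three observations.

**(B1)** *If $b_j\to0$, then $H_j\to\mathbb R^3$. If also $b_j\ge\varepsilon$, then $Y_j$ has curvature $O(b_j)$ on bounded sets.*

Indeed, $\mu_i\le\max(b_i,\varepsilon)$ for all $i$. By Lemma 5(b) and $\eta\ll\varepsilon$, the curvature measures of nearby models agree weakly up to $o(\varepsilon)$.

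**(B2)** *On the seams, $b_j\ge c(\eta,\lambda,L)>0$ for all sufficiently small $\zeta$.*

Otherwise let $\zeta\to0$ with $\eta,\lambda,L$ fixed. The net points in $\{2\ell_y\le d(\cdot,y)\le3\ell_y\}$ are at bounded graph distance from $j$, so their numbers $e_i$ tend to zero. By (F2) and (F3), the limit of $(X,d/r_y,y)$ is a cone that is flat on an annulus. Its cross-section is a noncollapsed limit of Alexandrov spheres, hence a sphere. So the cone is $\mathbb R^3$, contradicting that $y$ is essential.

**(B3)** *When $b_j\to0$, charts can be transferred between neighbouring hosts, and from $P_j$ to $H_j$ if $b_j\ge\varepsilon$. The transfer changes them by $o(b_j)$ and does not change $h$.*

By (F2) and compactness, a harmonic map of bounded defect has a counterpart on a slightly smaller ball in any sufficiently close space. The two maps are as close as we wish. So are the measures $(I-a)\mathcal H^3$ and $|I-a|\mathcal H^3$, in the weak sense. Now use $\eta\ll\varepsilon$, (B2), and the smallness of $\zeta$.

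### Local models

Define Riemannian manifolds $(N_j,g_j)$ and maps $f_j:B_W(x_j,3)\to N_j$ as follows.

* If $b_j\ge\varepsilon$, put $N_j=\tilde P_j$, and let $f_j$ be the approximation to $P_j$.
* If $b_j<\varepsilon$, choose a harmonic map $u_j$ on $B_{H_j}(x_j,10)$ of defect at most $2b_j$. Put $N_j=(B(u_j(x_j),5),g[u_j])$. Let $f_j$ be nearest-point projection to $H_j$, followed by $u_j$.

Let $B_j(s)$ be the ball of radius $sr_*$ about $f_j(x_j)$. The models have uniformly bounded geometry. The image of $f_j$ is $o(b_j)$-dense in $B_j(100)$, and the preimage of this ball lies in $B_W(x_j,1/10)$. Lemmas 4(c) and 5(a) give
$$m(g_j)\ge K\rho_j^2-o(b_j).\tag{6}$$

For $i\sim j$, there are smooth embeddings $\tau_{ij}:B_j(100)\to N_i$, with $\tau_{jj}=\mathrm{id}$, such that in common units
$$\tau_{ij}^*g_i=g_j+o(b_j)\ \text{ smoothly},\qquad\tau_{ij}f_j=f_i+o(b_j).\tag{7}$$
If $b_j$ stays away from zero, both models are of the first kind, and (7) follows from Lemma 5(a),(b).

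If $b_j\to0$, use (B1), (B3) and Lemma 5(e). They show that a model of either kind has the form $I+b_j\Phi*h+o(b_j)$, where $h$ comes from a chart on $H_j$. This chart agrees with the model's map up to $o(b_j)$. Lemma 4(d) then gives (7).

Finally, on overlaps,
$$\tau_{li}\tau_{ij}=\tau_{lj}+o(b_j)\quad\text{smoothly}.\tag{8}$$
The $C^0$ estimate follows from (7) and density. Both sides preserve the metrics up to $o(b_j)$. The transformation law for Christoffel symbols and interpolation give the derivative estimates on smaller overlaps.

### Gluing

**Lemma 7.** *There are a closed Riemannian $G$-manifold $(M,g)$ and an equivariant map $f:W\to M$ with $o(\rho)$-dense image, with the following properties.*

*(a) The manifold $M$ is covered by copies of the balls $B_j(1/2)$, on which $\rho_j^{-2}g=g_j+o(b_j)$ smoothly.*

*(b) Whenever $W$ converges to $P$ at scale $\rho$, the manifold $M$ converges smoothly to $\tilde P$ at that scale, and $f$ converges to the identity.*

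*Proof.* Let $z_j$ be normal coordinates at $f_j(x_j)$, divided by $r_*$. Choose a cutoff $\chi$ equal to 1 on $[0,3]$ and to 0 on $[4,\infty)$, and put $\Theta_j=\chi(|z_j|)(1,z_j)\in\mathbb R^4$. Define maps to $(\mathbb R^4)^J$ by
$$F=(\Theta_if_i)_i\ \text{ on }W,\qquad\Psi_j=(\Theta_i\tau_{ij})_{i\sim j}\ \text{ on }B_j(20).$$
Undefined components are zero. Only boundedly many components are nonzero near any point. By (7) and (8),
$$\Psi_jf_j=F+o(b_j),\qquad\Psi_i\tau_{ij}=\Psi_j+o(b_j),$$
the second estimate holding smoothly.

The disc $\Sigma_j=\Psi_j(B_j(3))$ is a graph over $z_j$ with uniformly bounded derivatives. For a small uniform $c$, let $V_j$ be the $c$-neighbourhood of $\Psi_j(B_j(1))$. On $V_j$, let $\Pi_j$ be nearest-point projection to $\Sigma_j$. Let $Q_j(y)$ be the orthogonal projection to the normal space at $\Pi_j(y)$.

The $j$th component shows that a point $\Psi_i(p)$ close to $V_j$ has $i\sim j$ and $\tau_{ji}(p)\in B_j(2)$. Hence $\Sigma_i$ and $\Sigma_j$ are $o(b_j)$-close near $V_i\cap V_j$. Therefore $\Pi_i-\Pi_j$ and $Q_i-Q_j$ are smoothly $o(b_j)$ there.

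On the $c/2$-neighbourhood $V$ of $F(W)$, take a partition of unity $\theta_j$ subordinate to the $V_j$, with uniformly bounded derivatives. Put $\Pi=\sum\theta_j\Pi_j$, and let $Q$ be the orthogonal projection nearest to $\sum\theta_jQ_j$. Define
$$M=\{y\in V:Q(y)(y-\Pi(y))=0\}.$$
After applying $Q_j$, the defining equation is an $o(b_j)$-perturbation of $y-\Pi_j(y)=0$. By the implicit function theorem, $M$ is locally an $o(b_j)$ normal graph over $\Sigma_j$. It lies within $o(1)$ of $F(W)$, so it is a closed manifold.

Set
$$g=\sum_j\theta_j\,\rho_j^2\,(\Psi_j^{-1}\Pi_j)^*g_j,$$
and let $f(x)$ be the point of $M$ nearest to $F(x)$. Part (a) follows from (7).

In a limit at scale $\rho$, every model becomes an open part of $\tilde P$. The maps $\Psi_j$ become restrictions of one embedding of $\tilde P$, namely the limit of $F$. This proves (b). ∎

The resulting sequence $(M_k,g_k)$ is controlled at every scale, in the following sense.

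**(∗)** *For all $p_k\in M_k$ and $r_k\in(0,1]$, a subsequence of $(M_k,r_k^{-2}g_k,p_k)$ converges to a noncollapsed $\mathrm{RCD}(-2r_\infty^2,3)$ space, where $r_\infty=\lim r_k$. Its balls of radius less than $1/r_\infty$ are $v$-noncollapsed. The volume measures converge to a measure that is at most $\mathcal H^3$.*

If $r_k/\rho$ is bounded, the limit is $\mathbb R^3$ or a rescaled $\tilde P$.

Suppose $r_k/\rho\to\infty$. Lemmas 7 and 5(d) show that $f$ almost preserves distances of size $A\rho$ when $A$ is large. Apply this to the chains in (W3), and to subdivisions of geodesics of $M$. It follows that $M$ and $W$ have the same limit, which is described by (W2). Since $\tilde w\le w$, we also have
$$\int_M\theta_j\le\int_W\theta_j\circ F+o(\rho_j^3).$$
Summation gives the assertion about measures, and (∗) follows.

Taking $r_k=1$ shows that $M_k\to X$ equivariantly.

## 7. Absorbing the error

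Put $S=R+7$. By (6) and Lemma 7, near $f(x_j)$ we have
$$m\ge K-o(b_j)\rho_j^{-2},\qquad S\ge1-o(b_j)\rho_j^{-2}.\tag{9}$$
Choose $D=D(v)\ge200$ such that a flat ball of radius $D$ in a member of $\mathcal S$ contains a concentric Euclidean ball of radius 100. This is possible by the Cheeger–Gromov–Taylor injectivity radius estimate.

**Lemma 8.** *There is $c>0$ such that, far along the sequence, every peak $j$ has a point $y_j$ within $2D\rho_j$ of $f(x_j)$ with*
$$S\ge c\,b_j\rho_j^{-2}\quad\text{on }B(y_j,\sigma\rho_j).$$

*Proof.* Suppose this fails along a sequence of peaks with $c\to0$. Write $b=b_j=\beta_j$. By (9), $\rho_j^2=o(b)$.

*Case 1: $b$ stays away from zero.* Take the limits $P$ and $\tilde P$ at $x_j$. By Lemma 5(c), $P$ is flat on the ball of radius $D$. Hence $\mu_j\to0$. Harmonic approximation of Euclidean coordinates gives $e_j\to0$. Thus $\beta_j\to0$, a contradiction.

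*Case 2: $b\to0$.* Every nearby index $i$ has a chart $u_i$ of defect $O(b)$, which we transfer to $H_j$. By Lemma 4(d), the tensors $\mathrm{Rm}'(h_i)$ agree on overlaps. They define a distribution $\mathcal R$ with nonnegative Ricci part, because $\kappa=0$.

By Lemma 7, the functions $\rho_j^2S/b$ converge to $\Phi*\operatorname{scal}\mathcal R$. Since $\Phi$ is positive on the unit ball, our assumption forces $\operatorname{scal}\mathcal R=0$ on the ball of radius 50. The Ricci part therefore vanishes there. Because the dimension is three, $\mathcal R=0$ there.

If $\mu_j\ge\varepsilon$, Lemma 5(e) now gives $\mu_j=o(b)$. So it remains to prove $e_j=o(b)$.

For $d(x_i,x_j)\le6$, the tensor $h_i$ is harmonic and $\mathrm{Rm}'(h_i)=0$. Saint-Venant's compatibility theorem gives $h_i=2\operatorname{sym}\nabla\xi_i$. The identity in Lemma 4(a) says that $\xi_i$ is harmonic. Approximate it by harmonic maps $\xi_{i,k}$ on $H_j$. Then
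$$u_i'=u_i+b\,\xi_{i,k}$$
has defect $o(b)$ on $B(x_i,9)$.

Let $b'=o(b)$ dominate these defects and $\rho_j^2$. The balls $B(x_i,8)$ cover $B(x_j,12)$, and each contains $B(x_j,1)$. Apply Lemma 4(d) with $b'$, and align the maps $u_i'$ on this common ball. They then agree up to $O(b')$, together with their gradients, on all overlaps.

Patch them with a Lipschitz partition of unity, $u=\sum\chi_iu_i'$. Then $\|I-a(u)\|_1=O(b')$. For $\psi\in W_0^{1,2}(B(x_j,11))$,
$$\Big|\int\langle\nabla u,\nabla\psi\rangle\Big|=\Big|\sum_i\int\langle\nabla(u-u_i'),\nabla(\chi_i\psi)\rangle\Big|\le Cb'\|\psi\|_{W^{1,2}}.$$
So the harmonic replacement of $u$ on $B(x_j,11)$ has defect $O(b')$. Thus $\beta_j=o(b)$, a contradiction. ∎

For indices that are not peaks, put $y_j=f(x_j)$.

For a symmetric form $A$, let $\mathrm{Rm}_A$ be the curvature tensor whose sectional curvature on a plane is the trace of $A$ on that plane. Put
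$$q(A)=m(\mathrm{Rm}_A)+4\delta\operatorname{tr}A.$$
This function is positively homogeneous and superadditive. For $g'=e^{-2\varphi}g$, the conformal change formula gives
$$e^{-2\varphi}(m+\delta R)(g')\ge(m+\delta R)(g)+q(\operatorname{Hess}\varphi)-C|\nabla\varphi|^2.\tag{10}$$

**Bump functions.** In units of $\rho_j$, there is a smooth function $\varphi_j$, supported in $B(y_j,6D)$, with $\|\varphi_j\|_{C^2}\le C(v,\delta)$ and
$$q(\operatorname{Hess}\varphi_j)\ge\begin{cases}-C_1&\text{everywhere},\\ 0&\text{outside }B(y_j,\sigma),\\ 1&\text{on }B(y_j,5D)\setminus B(y_j,\sigma),\end{cases}$$
where $C_1=C_1(v,\delta)$.

To construct it, choose a smooth $\psi(r)$ that is constant near 0, equals $\exp(-\Lambda/(\sigma-r))$ on $[\sigma/10,\sigma)$, and vanishes for $r\ge\sigma$. If $r$ is the distance from a point and $\Lambda$ is large, then
$$q(\operatorname{Hess}\psi(r))\ge4\delta\psi''-C|\psi'|>0\qquad(\sigma/10\le r<\sigma).$$
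Sum the functions $\Lambda_1^{-d(p,y_j)/\sigma}\psi(d(\cdot,p))$ over a maximal $\sigma/100$-separated subset of $B(y_j,5D)$.

At a point $z\notin B(y_j,\sigma)$, negative terms come only from boundedly many $p$ within $\sigma/10$ of $z$. Suppose there is such a $p$, or that $z\in B(y_j,5D)$. Move a distance $\sigma/2$ from $z$ towards $y_j$, and take a net point there. It contributes a definite positive term, with a weight larger by a factor of at least $\Lambda_1^{1/3}$. For large $\Lambda_1$, a multiple of the sum has the required properties.

**The correction.** The supports of the $\varphi_j$ overlap at most $N_0(v,|G|)$ times. Neither $N_0$ nor $C_1$ depends on $L$, so we may fix $L=4N_0C_1+4$. Put
$$\varphi=\vartheta\sum_jb_j\varphi_j,$$
where $\vartheta\to0$ so slowly that the errors $o(b_j)$ in (9) are $o(\vartheta b_j)$.

Fix $p\in M$, and let $b$ and $\rho$ be the values at an index whose model covers $p$. All the $b_j$ that contribute at $p$ are comparable to $b$. Among indices with $p\in B(y_j,\sigma\rho_j)$, choose one with $b_j$ largest. There are three cases.

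1. If there is no such index, every term is nonnegative, and the covering index gives $q(\operatorname{Hess}\varphi)\ge\vartheta b\rho^{-2}$.
2. If $j$ is not a peak, it has a neighbour $i$ with $b_i=Lb_j$. By maximality, $p\notin B(y_i,\sigma\rho_i)$. The choice of $L$ gives $q(\operatorname{Hess}\varphi)\ge\vartheta b_j\rho^{-2}$.
3. If $j$ is a peak, then $q(\operatorname{Hess}\varphi)\ge-2N_0C_1\vartheta b_j\rho^{-2}$, while Lemma 8 gives $\delta S\ge\delta c\,b_j\rho_j^{-2}$.

Also $|\nabla\varphi|^2\le C\vartheta^2b\rho^{-2}$. In every case, (9) eventually gives
$$m+\delta S+q(\operatorname{Hess}\varphi)-C|\nabla\varphi|^2\ge K.$$
Since $\varphi\to0$ uniformly, (10) yields $(m+\delta R)(g')\ge K-8\delta$, and (∗) is preserved.

Property (∗) expresses uniform approach to a fixed compact class, so it survives a diagonal argument in $\delta$. We have proved the following.

**Proposition 9.** *There are closed Riemannian $G$-manifolds $(M_k,g_k)$ converging equivariantly to $X$, satisfying (∗), with*
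$$m+\delta_kR\ge K-8\delta_k,\qquad\delta_k\to0.$$

## 8. The Ricci flow

### Preservation of pinching

The following estimates are variants of those in [S1, CXZ]. Let $0<\delta\le1/10$.

* A bound $m+\delta R\ge c$ with $c\ge0$ is preserved.
* If $m+\delta R\ge-\kappa$ initially, with $\kappa>0$, then for a universal $C$,
$$m+(\delta+4\kappa t)R\ge-\kappa(1+C\kappa t)\qquad(\kappa t\le1/C).\tag{11}$$

These conditions are convex, so by Hamilton's maximum principle [Ha] it suffices to check the curvature ODE. In terms of principal sectional curvatures, it reads $k_1'=2(k_1^2+k_2k_3)$, and cyclically.

Put $n=1$ in case (Ric), $n=2$ in case (Sec), and $s=R-nm$. For fixed $\alpha\in[0,\frac12]$,
$$(m+\alpha R)'\ge s(m+\alpha s).$$
In case (Ric), this follows from $m'\ge ms$ and $R'=2|\mathrm{Ric}|^2\ge s^2$. In case (Sec), it follows by substituting $k_2k_3\ge m(k_2+k_3)-m^2$.

On the boundary $m+\alpha R=c$, the right side equals $s(c-\alpha nm)$. If $c\ge0$, it is nonnegative for either sign of $m$. This proves the first assertion.

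For (11), rescale so that $\kappa=1$. Then $-2\le c\le-1$. If $R\ge0$, the right side is at least $-2s\ge-4R-8$. If $R<0$, the inequality $R\ge3nm$ bounds both $R$ and $m$. In both cases, the additional terms $\alpha'R-c'=4R+C$ suffice.

### A uniform existence time

Let $g_k(t)$ be the flows starting from the metrics in Proposition 9. They satisfy $R\ge-C$. Put $A=2A_0(v)$. Let $T_k>0$ be the largest time, at most a small constant, up to which
$$t|\mathrm{Rm}|\le A,\qquad d_0(x,y)\le\sqrt t\ \Longrightarrow\ d_t(x,y)\le2\sqrt t.\tag{12}$$
The Hamilton–Perelman distance estimate, subdivision of geodesics, and the pinching estimates give, on $(0,T_k]$,
$$d_0-C\sqrt t\le d_t\le2d_0+2\sqrt t,\qquad\mathrm{Ric}\ge-C\delta_k/t-C.\tag{13}$$

Suppose $T_k\to0$ along a subsequence. Rescale so that $T_k=1$, and centre at a point where one of the bounds in (12) is attained. By (∗), the initial metrics converge to an $\mathrm{RCD}(0,3)$ space $(Z,d)$ in which all balls are $v$-noncollapsed.

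For $t\ge t_k:=\sqrt{\delta_k}$, we have $\mathrm{Ric}\ge-o(1)$. By (13), the metrics at time $t_k$ subconverge to a distance $d'$ on $Z$ with $d\le d'\le2d$.

**Claim.** $d'=d$.

The space $(Z,d')$ has Hausdorff dimension three, so the volumes at time $t_k$ converge to $\mathcal H^3_{d'}$. The scalar curvature bound and (∗) give $\mathcal H^3_{d'}\le\mathcal H^3_d$.

At almost every point of the rectifiable space $(Z,d)$, the metric differential of the identity into $(Z,d')$ is a norm dominating the Euclidean norm. By the area formula [AK], its Jacobian is at most 1. The two norms are therefore equal. Hence $|\nabla d'(x,\cdot)|\le1$ almost everywhere on $(Z,d)$. The Sobolev-to-Lipschitz property gives $d'\le d$, proving the claim.

The limit distances at positive times now satisfy
$$d-C\sqrt t\le d_t\le d.$$
So the second bound in (12) is not attained.

Every time slice of the limit also has the same asymptotic cones as $Z$. By volume convergence and Bishop–Gromov, all its balls are $v$-noncollapsed. The flows therefore converge smoothly at positive times, and (F5) gives $|\mathrm{Rm}|\le A/2$ at time 1. So the first bound is not attained either. This contradiction shows that $T_k\ge T>0$.

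### The limit flow

Repeat the proof of the claim without rescaling. Now $Z=X$, and $\mathrm{Ric}\ge-C$ for $t\ge t_k$. The limit distances satisfy
$$d-C\sqrt t\le d_t\le e^{Ct}d.\tag{14}$$
After decreasing $T$, volume convergence gives noncollapsing at positive times. Hamilton's compactness theorem yields a flow $(M,g(t))$ on a closed manifold, with an isometric $G$-action.

The metrics $g(t)$, $t>0$, are mutually bi-Lipschitz. So (14) shows that the limiting equivariant map $X\to M$ is a continuous bijection, hence a homeomorphism.

If $K\ge0$, the pinching estimates give $m\ge K$ in the limit. If $K<0$, they give
$$m+4|K|tR\ge K-Ct.\tag{15}$$
In particular $m\ge-C_2$ for some $C_2\ge1$. This proves Theorem 1, except for the sharp approximation when $K<0$.

## 9. The sharp negative bound and the corollaries

Assume $K<0$ and fix a small $\epsilon>0$. Put
$$\mathcal B_t=\{m(g(t))\le0,\ tR\ge\epsilon\}.$$
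Outside $\mathcal B_t$, inequality (15) gives $m\ge K-4\epsilon-Ct$. We correct the metric near $\mathcal B_t$.

Take a parabolic blow-up at points of $\mathcal B_t$ as $t\to0$. By (14), the limit has asymptotic volume ratio at least $v$. It is nonflat, satisfies $m\ge0$, and has $m=0$ at the base point at time 1.

By the strong maximum principle [Ha], its universal cover is $\mathbb R\times\Sigma$, where $\Sigma$ is a positively curved plane. Euclidean volume growth makes the fundamental group finite. It is then trivial, since it acts freely on a space homeomorphic to $\mathbb R^3$.

By Shi's estimates and the Cohn-Vossen inequality, the set $\{R\ge\epsilon/2\}\subset\Sigma$ is covered by at most $N(\epsilon)$ unit balls centred in it. The surfaces pointed at these centres belong to a compact family of time slices of nonflat flows. Every surface in this family has positive curvature.

Each such surface has a smooth, Lipschitz, strictly convex exhaustion function [GW]. Take a large multiple, compose it with a function whose slope decreases slowly from 1 to 0, and subtract a constant. For any $\gamma>0$, this gives a compactly supported function with Hessian $>1$ on the closed unit ball and $>-\gamma$ everywhere. By compactness, its support radius and $C^2$ norm can be bounded uniformly.

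For large $\Lambda$, sum these functions over the centres within $2\Lambda$ of the base point. Multiply by a cutoff in the $\mathbb R$ direction that equals 1 on $[-2\Lambda,2\Lambda]$ and is supported in $[-3\Lambda,3\Lambda]$. If $N\gamma$ is small and $\Lambda$ is large, the result has three properties:

* it is supported in the ball of radius $5\Lambda$;
* its Hessian is at least $-2N\gamma$ everywhere;
* on $\{R\ge\epsilon/2\}\cap B(3\Lambda/2)$, its Hessian has trace at least $1/2$ on every 2-plane.

The last property holds because every 2-plane contains a direction tangent to $\Sigma$.

For small $t$, transplant these functions to $(M,g(t)/t)$ at a maximal $\Lambda$-separated subset of $\mathcal B_t$. By Bishop–Gromov, the overlap of their supports is bounded independently of $\gamma$ and $\Lambda$. Sum them, multiply by $4C_2t$, and average over $G$.

For sufficiently small $\gamma$, we obtain a function $\varphi$ with
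$$\operatorname{Hess}\varphi\ge-\epsilon g(t),\qquad|\varphi|+|\nabla\varphi|^2=O(t).$$
On $\mathcal B_t$, its Hessian has trace at least $C_2$ on every 2-plane. Therefore, for small $t$,
$$m(e^{-2\varphi}g(t))\ge K-9\epsilon.$$
Let $\epsilon\to0$ and $t\to0$, and rescale by factors tending to 1. This completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** Theorem 1 gives sufficiency, and the convergence is noncollapsed because $X$ has dimension three. Necessity follows from stability of the curvature conditions and from [S1]. ∎

**Proof of Corollary 3.** (a) By [DP], $X=\hat X/G$, where $|G|\le2$ and $\hat X$ is a noncollapsed $\mathrm{RCD}(K,3)$ topological manifold. Apply Theorem 1 to $\hat X$, and let $G$ act antipodally on a small round sphere $S^2_r$. The quotient $((\hat X,g_i)\times S^2_r)/G$ is smooth and has $\mathrm{Ric}\ge K$. It converges to $X$, with normalized measures, as $r\to0$ and $i\to\infty$.

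(b) Double $X$ along its boundary, if it has one. Then pass to the ramified orientation cover if the result is not a manifold. Both operations preserve the curvature bound, and the final space is a manifold (Perelman's doubling theorem; see [GG]). The reflection lifts, so $X=\hat X/G$ with $|G|\le4$. Such a group acts freely by translations on a flat two-torus. Repeat the construction in (a) with a small torus in place of the sphere. ∎
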